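\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}
\allowdisplaybreaks[4]

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\ol}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{On the uniqueness of Lagrangian translating solitons
with two prescribed planes at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the Lagrangian translating solitons in $\C^n$, $n\geq2$, with
bounded angle and bounded area ratios, whose blow-down consists of two planes
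which meet along a line and have different angles. Such a soliton is a pair of
planes or one of the explicit examples of Joyce, Lee and Tsui. Together with a
theorem of Lotay, Schulze and Sz\'ekelyhidi, this determines all non-static,
exact, almost calibrated ancient Lagrangian mean curvature flows in $\C^2$ of
entropy less than $3$.
\end{abstract}

\section{Introduction}

Let $L$ be an oriented Lagrangian submanifold of $\C^n$ ($n\geq2$), with
coordinates $z_j=x_j+iy_j$. Its \emph{Lagrangian angle} $\theta$ is defined by
$dz_1\wedge\dots\wedge dz_n|_L=e^{i\theta}\,d\mathrm{vol}_L$.
This paper concerns the complete solutions of
\begin{equation}\label{eqn.tr}
d(\theta+y_n)=0\quad\text{on }L
\end{equation}
with prescribed asymptotic behavior at infinity. For a gradient graph
$\{x+iDu(x)\}$ the equation reads
\[
\sum_{j=1}^n\arctan\lambda_j(D^2u)=\Theta-u_{x_n}.
\]
It is the special Lagrangian equation of Harvey and Lawson \cite{HL82} for the
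holomorphic volume form $e^{z_n}dz_1\wedge\dots\wedge dz_n$. The mean curvature
vector of $L$ is $H=J\nabla\theta$, so \eqref{eqn.tr} is equivalent to
$H=e^\perp$, where $e=\p/\p x_n$. In other words $L+te$ is a mean curvature
flow, and $L$ is called a \emph{translating soliton}, or \emph{translator}.

For constant angle, the behavior at infinity has been studied extensively. An
exterior solution with supercritical phase is asymptotic to a quadratic
polynomial \cite{LLY20}. Conversely, Z.~Li \cite{Li19} solved the exterior
Dirichlet problem with a prescribed quadratic polynomial at infinity, and Lei
and Li \cite{LL26} have extended this to all phases and all asymptotic matrices.
A single planar end is therefore very flexible. Rigidity appears when two ends
have to be joined into one complete solution. Imagi, Joyce and Oliveira dos
Santos \cite{IJS16} proved by Floer theory that, for $n\geq3$, the necks of
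Lawlor \cite{Law89} are the only embedded exact special Lagrangians asymptotic
to two transverse planes. See \cite{LLS21} for weaker asymptotic assumptions,
and the recent papers of Lee \cite{Lee26} and of X.~Li and Wang \cite{LW26} for
stationary integral cycles.

The counterparts of the Lawlor necks for \eqref{eqn.tr} were found by Joyce, Lee
and Tsui \cite{JLT10}. They are among the proposed singularity models of
Lagrangian mean curvature flow \cite{Joy15}, and their blow-downs are pairs of
planes meeting along a line. Other examples of translators, and rigidity
theorems for planes, can be found in \cite{CL12,NT13}. Lotay, Schulze and
Sz\'ekelyhidi \cite{LSS24} proved that an exact, almost calibrated ancient flow
with a blow-down of this kind must be a translator. This leaves the question
whether the translator is one of the examples in \cite{JLT10}. We show that it
is, in every dimension.

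\bigskip

Throughout, $L$ is smooth, properly immersed and without boundary, and
$\theta$ is a real-valued function. We assume
\begin{equation}\label{eqn.hyp}
\sup_L|\theta|<\infty,\qquad
\sup_{z\in\C^n,\,r>0}r^{-n}\,\mathrm{Area}\big(L\cap B_r(z)\big)<\infty.
\end{equation}
Consider the rescaled flows $M^\tau_t:=\tau^{-1/2}(L+\tau te)$. Let $P_1,P_2$ be
oriented Lagrangian subspaces with angles $\theta_1,\theta_2\in\R$. We say that
$L$ has the \emph{blow-down} $(P_1,\theta_1)+(P_2,\theta_2)$ if, for some
sequence $\tau_k\to\infty$,
\begin{equation}\label{eqn.bd}
\int_{M^{\tau_k}_{-1}}f(\theta)\,\chi\longrightarrow
f(\theta_1)\int_{P_1}\chi+f(\theta_2)\int_{P_2}\chi,
\quad\forall f\in C(\R),\ \chi\in C_c(\C^n).
\end{equation}
This is the usual mode of convergence for such flows \cite{Nev07,NT13}.

Since $y_n$ is bounded on each component of $L$, both planes lie in $\{y_n=0\}$,
and hence contain $e$. Suppose that $P_1\cap P_2$ is a line and that
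$\theta_1>\theta_2$. Put $m:=n-1$ and $z':=(z_1,\dots,z_m)$. A unitary change of
$z'$ and a choice of the lift $\theta$ give
\begin{equation}\label{eqn.norm}
P_1=\R^m\times\R,\quad
P_2=\mathrm{diag}(e^{i\phi_1},\dots,e^{i\phi_m})\R^m\times\R,\quad
\theta_1=0,\quad\theta_2=-\delta,
\end{equation}
with $\phi_j\in(0,\pi)$ and $\delta>0$. The number
\begin{equation}\label{eqn.mu}
\mu:=(\delta+\phi_1+\dots+\phi_m)/\pi
\end{equation}
is then a positive integer.

For $a=(a_1,\dots,a_m)\in(0,\infty)^m$ and $s\in\R$, set
\begin{equation}\label{eqn.jltdef}
\begin{gathered}
W(s):=\frac{e^{s^2}\prod_j(1+a_js^2)-1}{s^2},\qquad
\rho_j(s):=\big(a_j^{-1}+s^2\big)^{1/2},\\
h(s):=\int_{-\infty}^s\frac{dr}{\sqrt{W(r)}},\qquad
\psi_j(s):=\int_{-\infty}^s\frac{dr}{\rho_j(r)^2\sqrt{W(r)}},
\end{gathered}
\end{equation}
and $\omega_j:=\rho_je^{i\psi_j}$. The \emph{Joyce--Lee--Tsui translator} is
\[
L_a:=\Big\{\Big(\xi_1\omega_1(s),\dots,\xi_m\omega_m(s),\
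\tfrac12s^2-\tfrac12|\xi|^2+ih(s)\Big)\ \Big|\ \xi\in\R^m,\ s\in\R\Big\}.
\]
By \cite[Theorem D]{JLT10}, the map
$a\mapsto(\psi_1(+\infty),\dots,\psi_m(+\infty))$ is a bijection onto
$\{\phi\in(0,\pi)^m\mid\sum\phi_j<\pi\}$. Our main result is the following.

\begin{theorem}\label{thm.main}
Let $L\subset\C^n$, $n\geq2$, be a translator satisfying \eqref{eqn.hyp}.
Suppose that $L$ has a blow-down $(P_1,\theta_1)+(P_2,\theta_2)$, where
$P_1\cap P_2$ is a line and $\theta_1>\theta_2$, normalized as in
\eqref{eqn.norm}. Then one of the following holds.
\begin{enumerate}[\quad(i)]
\item $L$ is the union of two affine planes.
\item $\mu=1$, and $L$ is a translate of $L_a$, where $a$ is the unique
parameter with $\psi_j(+\infty)=\phi_j$ for all $j$.
\end{enumerate}
\end{theorem}

Recall that a Lagrangian, or a Lagrangian flow, is \emph{almost calibrated} if
$\sup\theta-\inf\theta<\pi$. It is \emph{exact} if $\sum(x_jdy_j-y_jdx_j)$
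restricts to an exact form. Its \emph{entropy} is the supremum of the Gaussian
area over all centers and scales. Blow-downs of an ancient flow $M_t$ are
defined by \eqref{eqn.bd} with $M_t^\tau=\tau^{-1/2}M_{\tau t}$.

\begin{corollary}\label{cor.anc}
Let $M_t$ be a smooth, properly immersed, exact, almost calibrated ancient
Lagrangian mean curvature flow in $\C^n$ with uniformly bounded area ratios.
Suppose that it has a blow-down $(P_1,\theta_1)+(P_2,\theta_2)$, where
$P_1\cap P_2$ is a line and $\theta_1\neq\theta_2$. Then $M_t$ is a static pair
of planes or, up to a rigid motion and a parabolic dilation, $M_t=L_a+te$.
\end{corollary}

\begin{corollary}\label{cor.C2}
Let $n=2$. Up to rigid motions and dilations, the following hold.
\begin{enumerate}[\quad(i)]
\item An almost calibrated translator of entropy less than $3$ is a union of
planes or some $L_a$.
\item A smooth, properly immersed, exact, almost calibrated ancient flow of
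entropy less than $3$ is special Lagrangian, a union of planes, or some
$L_a+te$.
\end{enumerate}
\end{corollary}

\begin{remark}
\begin{enumerate}[(1)]
\item
Theorem~\ref{thm.main} does not assume that $L$ is exact, embedded or almost
calibrated. It requires no curvature bound, no topological condition and no
rate of convergence in \eqref{eqn.bd}. As far as we know, it is new even for
$n=2$.

\item
If $\theta_1=\theta_2$, then $\theta$ is constant by Lemma~\ref{lem.bd} below.
Thus $L$ is the product of a line with a special Lagrangian in $\C^{n-1}$, and
one is back to the question studied in \cite{IJS16,LLS21,Lee26,LW26}. We do not
treat planes with higher multiplicity, or planes which meet in more than a
line.

\item
The key point of the proof is an explicit function
$\Phi(z',\theta)\geq0$, comparable to the squared distance from $z'$ to a
Lagrangian plane that rotates with $\theta$. It vanishes on $L_a$, and it is a
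subsolution of the drift Laplacian on \emph{every} translator whose angle has
the appropriate range. Like the subsolutions of \cite{Li19}, it comes from an
ordinary differential equation attached to a family of quadrics. Here the
equation is the one in \cite{JLT10}, which goes back to \cite{Law89}.

\item
The use of the angle to tell the two sheets apart is an idea from
\cite{Nev07,LSS24}. The case $\mu\geq2$ is excluded by a weighted version of the
quaternionic calibrations of Nance \cite{Nan87}.
\end{enumerate}
\end{remark}

The paper is organized as follows. Section~\ref{sec.prel} contains the notation
and the known results that we use. In Section~\ref{sec.quant} we study the
curves $\omega_j$ and state an inequality for minors. Section~\ref{sec.proof}
contains the proof of Theorem~\ref{thm.main}: we construct $\Phi$, determine the
asymptotic behavior of $L$, and then treat the cases $\mu=1$ and $\mu\geq2$. The
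inequality for minors is proved in the appendix.

\section{Preliminary}\label{sec.prel}

\subsection{Notation}

We write $D$ for ambient derivatives. The symbols $\nabla$, $\Delta$ and $A$
denote the gradient, the Laplacian and the second fundamental form of $L$, or of
$M_t^\tau$. Integrals of functions are taken with respect to area. Define
\[
\cL f:=\Delta f+\nabla x_n\cdot\nabla f,\qquad
G_\tau(z):=(4\pi\tau)^{-n/2}\exp\Big(-\frac{|z-\tau e|^2}{4\tau}\Big).
\]
On a translator we have $\cL z=e^\perp+e^\top=e$. Therefore
\begin{equation}\label{eqn.harm}
\cL z_j=0\ \ (j\leq m),\qquad \cL y_n=\cL\theta=0,\qquad \cL x_n=1,\qquad
|\nabla\theta|=|H|\leq1.
\end{equation}

The index $\alpha\in\{1,2\}$ labels the two planes, and we write
$P_\alpha=P_\alpha'\times\R$. Let $p_\alpha$ be the orthogonal projection of
$\C^n$ onto $P_\alpha^\perp$. We shall use
\[
w_\alpha:=|\nabla p_\alpha|^2,\qquad
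\sigma:=x_n+\tfrac12\sqrt{1+|z'|^2},\qquad
q:=|z'|^2+|x_n|.
\]
Thus $w_\alpha$ is the sum of the squared sines of the angles between $TL$ and
$P_\alpha$. In particular
\begin{equation}\label{eqn.thetaw}
\mathrm{dist}(\theta-\theta_\alpha,\pi\Z)\leq C(n)\sqrt{w_\alpha}.
\end{equation}

\subsection{Some preliminary lemmas}

The first lemma is the weighted form of Huisken's monotonicity formula
\cite{Hui90,Eck04}, applied to the flow $L+te$.

\begin{lemma}\label{lem.mono}
Let $L$ be a translator with bounded area ratios. Suppose that $f\in C^2(L)$ has
polynomial growth, $f\geq0$ and $\cL f\geq0$. Then for $0<\tau'<\tau''$,
\[
\int_LfG_{\tau''}-\int_LfG_{\tau'}
\geq\int_{\tau'}^{\tau''}\!\!\int_L
\Big(\cL f+f\Big|H+\frac{(z-\tau e)^\perp}{2\tau}\Big|^2\Big)G_\tau\,d\tau.
\]
\end{lemma}

The second is White's local regularity theorem \cite{Whi05}.

\begin{lemma}\label{lem.white}
There is $\ve_0(n)>0$ with the following property. Consider a sequence of
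smooth, properly immersed mean curvature flows in a neighborhood of a space-time
point $X$. Suppose that their Gaussian density ratios are at most $1+\ve_0$ for
all centers in a fixed neighborhood of $X$ and all scales below a fixed $r>0$.
Then $A$ and all its derivatives are uniformly bounded near $X$.

In particular, if the flows converge as measures, locally uniformly in time, to
a static plane of multiplicity one, then they converge smoothly.
\end{lemma}

The third is due to Nance \cite{Nan87}.

\begin{lemma}\label{lem.nance}
Let $u_1,\dots,u_l$ be unit imaginary quaternions and let $c$ be a unit
quaternion. Then the $l$-form
$\Re\big[(dx_1+u_1dy_1)\wedge\dots\wedge(dx_l+u_ldy_l)\,c\big]$ on $\C^l$ has
comass at most one.
\end{lemma}

\begin{proof}
By Morgan's torus lemma (see \cite{Har90}), a form having exactly one factor
from each complex coordinate line attains its comass on a product of real lines
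$e^{it_1}\R\times\dots\times e^{it_l}\R$. There the value of our form is the
real part of a product of unit quaternions.
\end{proof}

We also need some standard consequences of Lemma~\ref{lem.mono}; compare
\cite{Nev07,NT13}.

\begin{lemma}\label{lem.bd}
Let $L$ be a translator satisfying \eqref{eqn.hyp} and \eqref{eqn.bd}, with
$\theta_1\geq\theta_2$.
\begin{enumerate}[\quad(i)]
\item For every $f\in C^2(\R)$ we have
$\int_Lf(\theta)G_\tau\to f(\theta_1)+f(\theta_2)$ as $\tau\to\infty$.
Moreover $\int_LG_\tau\leq2$ and $\theta_2\leq\theta\leq\theta_1$.
\item For $t'<t''<0$ and $r>0$,
\[
\int_{t'}^{t''}\!\!\int_{M_t^\tau\cap B_r}\big(|H|^2+|z^\perp|^2\big)\,dt\to0
\quad\text{as }\tau\to\infty.
\]
\item Let $\tau_k\to\infty$ be any sequence. Suppose that \eqref{eqn.bd} holds
with $M^{\tau_k}_{t_k}$ in place of $M^{\tau_k}_{-1}$, where the $t_k$ stay in a
compact subset of $(-\infty,0)$. Then it holds with $M^{\tau_k}_t$, locally
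uniformly in $t<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $f\geq0$ is convex, then $\int_Lf(\theta)G_\tau$ is nondecreasing in $\tau$.
Its limit is identified by \eqref{eqn.bd}, the Gaussian tails being controlled
by \eqref{eqn.hyp}. On the range of $\theta$, every $C^2$ function is a
difference of two such functions. The remaining claims in (i) follow by taking
$f=1$, $f=(\theta-\theta_1)_+^3$ and $f=(\theta_2-\theta)_+^3$.

For $f=1$ and $f=\theta^2$, the integrals on the right side of
Lemma~\ref{lem.mono} converge as $\tau''\to\infty$. They are scale invariant,
and $\cL\theta^2=2|H|^2$. This proves (ii).

Along the flow $\p_t\theta=\Delta\theta$. Hence, for smooth $f=f(\theta)$ and
smooth $\chi=\chi(z,t)$ with compact support in $z$,
\begin{equation}\label{eqn.ddt}
\frac{d}{dt}\int_{M^\tau_t}f\chi=\int_{M^\tau_t}
\Big(f\p_t\chi+fD\chi\cdot H-f'\nabla\theta\cdot\nabla\chi
-(f+f'')\chi|H|^2\Big).
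\end{equation}
Now (iii) follows from (ii).
\end{proof}

We call a sequence as in (iii) \emph{admissible}. If $\tau_k$ is admissible and
$\tau_k'/\tau_k$ has a limit in $(0,\infty)$, then $\tau_k'$ is admissible too,
because $P_1$ and $P_2$ are invariant under dilations.

\section{Quantities related to the Joyce--Lee--Tsui translators}
\label{sec.quant}

\subsection{The curves $\omega_j$ and their properties}

Fix $a\in(0,\infty)^m$. The function $h(s)$ in \eqref{eqn.jltdef} is increasing,
and from now on we use $h\in(0,h(+\infty))$ as the parameter of the curves. A
prime denotes $d/dh=\sqrt W\,d/ds$. Set
\[
V:=s\sqrt W,\qquad R:=\sqrt{1+V^2},\qquad \vartheta:=h+\sum_{j=1}^m\psi_j,
\]
and
\[
b_j:=\rho_j^{-2}+\frac1m,\qquad
B_j:=\rho_j^2b_j=1+\frac{\rho_j^2}{m},\qquad
S_j:=\sum_{l\neq j}b_l.
\]

\begin{lemma}\label{lem.omega}
The function $\vartheta$ increases from $0$ to $\pi$, and
$V+i=-Re^{-i\vartheta}$. Moreover
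\begin{equation}\label{eqn.omega}
\ol{\omega_j}\,\omega_j'=V+i,\qquad
\omega_j''=\kappa_j\omega_j,\qquad
\kappa_j-\frac{B_j''}{2B_j}=\frac{R^2S_j}{\rho_j^2B_j},
\end{equation}
where $\kappa_j:=V'\rho_j^{-2}-R^2\rho_j^{-4}$ is real.
\end{lemma}

\begin{proof}
By definition $(\rho_j^2)'=(s^2)'=2V$ and $\psi_j'=\rho_j^{-2}$. This is the
first identity in \eqref{eqn.omega}. Differentiating
$1+V^2=e^{s^2}\prod_j a_j\rho_j^2$, we obtain
\[
V'=R^2\Big(1+\sum_j\rho_j^{-2}\Big)=R^2\sum_jb_j=R^2\vartheta'.
\]
Since $V$ runs from $-\infty$ to $+\infty$, it follows that
$\vartheta=\pi/2+\arctan V$. This proves the first sentence of the lemma.

Differentiating $\omega_j'=(V+i)/\ol{\omega_j}$ gives
$\omega_j''=\kappa_j\omega_j$. Finally $B_j''=2V'/m$, so
\[
\kappa_j-\frac{B_j''}{2B_j}
=\frac{V'}{\rho_j^2B_j}-\frac{R^2}{\rho_j^4}
=\frac{V'-R^2b_j}{\rho_j^2B_j}
=\frac{R^2S_j}{\rho_j^2B_j}.\qedhere
\]
\end{proof}

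In particular $h(+\infty)=\pi-\sum\psi_j(+\infty)$. When $\mu=1$ and
$\psi_j(+\infty)=\phi_j$, the parameter $h$ therefore ranges exactly over
$(0,\delta)$.

\subsection{An inequality for minors}

For a complex $n\times m$ matrix $M$, let $M_l$ be its $l$-th row. Let $M^{(j)}$
be the square matrix obtained by deleting the $j$-th row.

\begin{lemma}\label{lem.minor}
Suppose that $M$ has operator norm at most one and that its last row is real.
Let $b_1,\dots,b_m>0$ and $S_j=\sum_{l\neq j}b_l$. Then for all real numbers
$t_1,\dots,t_m$,
\[
2\sum_{j=1}^mt_j\Im\det M^{(j)}
\leq\sum_{j=1}^mS_jt_j^2+\sum_{l=1}^m\frac{|\Im M_l|^2}{b_l}.
\]
\end{lemma}

\begin{proof}
See Section~\ref{sec.app}.
\end{proof}

\section{Proof of the main theorem}\label{sec.proof}

We first dispose of the case in which $L$ is disconnected. For a component $L'$,
the limit of $\int_{L'}G_\tau$ as $\tau\to\infty$ does not change when $L'$ is
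translated. Translating a point of $L'$ to the origin and using
Lemma~\ref{lem.mono}, we see that this limit is at least $1$. If it equals $1$,
then the flow of $L'$ is self-similar about a smooth point, so $L'$ is a plane.
Since $\int_LG_\tau\leq2$, a disconnected $L$ is a union of two planes.

From now on $L$ is \emph{connected}. After a translation in $y_n$ we have
$\theta=-y_n$. Since $\theta$ is not constant, Lemma~\ref{lem.bd}-(i) and the
strong maximum principle give
\begin{equation}\label{eqn.range}
0<y_n=-\theta<\delta\quad\text{on }L.
\end{equation}

\subsection{Construction of the subsolution}

In this subsection we assume $\mu=1$, and we choose $a$ with
$\psi_j(+\infty)=\phi_j$. By \eqref{eqn.range}, all the quantities of
Section~\ref{sec.quant} can be evaluated at $h=y_n$. Define on $L$ the smooth
functions
\begin{equation}\label{eqn.Phi}
f_j:=\Im\big(\ol{\omega_j(y_n)}\,z_j\big),\qquad
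\Phi:=\sum_{j=1}^m\frac{f_j^2}{2B_j}
=\sum_{j=1}^m\frac{\big(\Im(e^{-i\psi_j}z_j)\big)^2}{2b_j}.
\end{equation}
Since $b_j\geq1/m$, we have $0\leq\Phi\leq m|z'|^2/2$.

\begin{lemma}\label{lem.Phi}
$\cL\Phi\geq0$ on $L$.
\end{lemma}

\begin{proof}
Fix a point of $L$. Choose an oriented orthonormal basis $v_1,\dots,v_m,\nu$ of
the tangent space such that $\nabla y_n=\lambda\nu$ with $\lambda\in\R$. Regard
these vectors as the columns of a unitary matrix. Its determinant is
$e^{i\theta}=e^{-iy_n}$.

Let $M$ be the $n\times m$ matrix with entries $M_{lk}=e^{-i\psi_l}(v_k)_l$,
where $\psi_n:=0$. Its columns are orthonormal. Its last row is real, because
$\Im(v_k)_n=v_k\cdot\nabla y_n=0$.

In a unitary matrix, the cofactor of an entry equals the determinant times the
conjugate of that entry. Hence, for $j\leq m$,
\[
\det M^{(j)}=\pm e^{-i(\vartheta-\psi_j)}\,\ol{\nu_j}.
\]
By Lemma~\ref{lem.omega} we have
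$\omega_j'=-(R/\rho_j)e^{-i(\vartheta-\psi_j)}$. Therefore
\begin{equation}\label{eqn.cof}
\Im\big(\ol{\omega_j'}\,\nu_j\big)
=-\epsilon_j\frac{R}{\rho_j}\Im\det M^{(j)}
\end{equation}
for some signs $\epsilon_j\in\{1,-1\}$.

From \eqref{eqn.harm} and \eqref{eqn.omega} we get
\[
\cL f_j=\kappa_j\lambda^2f_j+2\lambda\Im\big(\ol{\omega_j'}\,\nu_j\big),
\qquad \cL B_j=B_j''\lambda^2.
\]
Also $v_k\cdot\nabla f_j=\rho_j\Im M_{jk}$ and $v_k\cdot\nabla B_j=0$. The chain
rule gives
\[
\cL\Big(\frac{f_j^2}{2B_j}\Big)
=\frac1{B_j}\Big|\nabla f_j-\frac{f_j}{B_j}\nabla B_j\Big|^2
+\frac{f_j\cL f_j}{B_j}-\frac{f_j^2\cL B_j}{2B_j^2}.
\]
In the first term we discard the component along $\nu$. Put
$t_j:=\epsilon_j\lambda f_jR/(\rho_jB_j)$. By \eqref{eqn.cof} and the last
identity in \eqref{eqn.omega},
\[
\cL\Big(\frac{f_j^2}{2B_j}\Big)
\geq\frac{|\Im M_j|^2}{b_j}-2t_j\Im\det M^{(j)}+S_jt_j^2.
\]
The sum over $j$ is nonnegative by Lemma~\ref{lem.minor}.
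\end{proof}

\subsection{Asymptotic behavior at infinity}

In this subsection $\mu$ is arbitrary. We first show that the two sheets of $L$
do not interact, even near the line $P_1\cap P_2$.

\begin{lemma}\label{lem.sep}
Let $\tau_k$ be admissible. Let $z^k\in L$ satisfy $q(z^k)=\tau_k$ and
$\sigma(z^k)\geq0$. Then
\[
\min_{\alpha=1,2}\big(w_\alpha+|\theta-\theta_\alpha|\big)(z^k)\to0.
\]
\end{lemma}

\begin{proof}
It suffices to argue along subsequences. At the time $t_k:=-x_n(z^k)/\tau_k$,
the point $z^k$ corresponds to a point of $M^{\tau_k}_{t_k}$ with $x_n=0$. We
may assume that these space-time points converge to $X=((\zeta',0),t_\infty)$.
Then $|\zeta'|^2+|t_\infty|=1$. Since $\sigma(z^k)\geq0$, we have
$t_\infty\leq0$.

\medskip
\emph{Step 1.}\quad
Consider any space-time point $X$ with time $t_\infty\leq0$ whose spatial part
is not on $P_1\cap P_2$. For small $r$, the Gaussian density ratios of
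$P_1\cup P_2$ at scale $r$, with centers near $X$, are less than $1+\ve_0/2$.
They are computed at negative times. By admissibility the corresponding ratios
of $M^{\tau_k}$ are less than $1+\ve_0$ for large $k$. By monotonicity the same
is true at all smaller scales.

Lemma~\ref{lem.white} now shows that a subsequence of the flows, together with
their angles, converges smoothly near $X$. For $t<t_\infty$ the limit is given
by \eqref{eqn.bd}, and by continuity this persists at $t=t_\infty$. This proves
the lemma when $\zeta'\neq0$.

It remains to consider $X=(0,-1)$. Write $\tau=\tau_k$ and $M_t=M_t^{\tau}$. For
$r\in[0,1]$, let $K_r$ be the part of the space-time track of $M_t$ where
\[
|z'|<1,\qquad|x_n|<1+r,\qquad|t+1|<\frac{1+r}4,\qquad
\Big|\theta+\frac\delta2\Big|<\frac{(1+r)\delta}8.
\]
Let $E(r,t)$ be the area of the slice of $K_r$ at time $t$, and let
$E(r):=\int E(r,t)\,dt$. By admissibility $E(1)\to0$ as $k\to\infty$. By the
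smooth convergence just proved, $K_1\subset\{|z'|<1/2\}$ for large $k$. Hence no
cutoff in $z'$ is needed below, and all integrals in Steps 2 and 3 are restricted
to the region corresponding to $|z'|<1$.

\medskip
\emph{Step 2.}\quad
We claim that, for $0\leq r<r'\leq1$,
\begin{equation}\label{eqn.cacc}
\iint_{K_r}|H|^2\leq\frac{C}{(r'-r)^2}E(r'),
\end{equation}
with $C$ independent of $k$.

Use a frame $v_1,\dots,v_m,\nu$ as in the proof of Lemma~\ref{lem.Phi}. The
cofactor of $\nu_n$ is $e^{i\theta}\ol{\nu_n}$, and $\Im\nu_n=\lambda$. This gives
the identity
\begin{equation}\label{eqn.flux}
\Im\big(e^{-i\theta}dz_1\wedge\dots\wedge dz_m\big)\wedge d\theta
=|H|^2\,d\mathrm{vol}_L.
\end{equation}
Let $g\geq0$ be a smooth function supported in
$\{|\theta+\delta/2|<\delta/4\}$. After multiplication by $g(\theta)$, the left
side of \eqref{eqn.flux} is the exterior derivative of
\[
\Im\big(e^{-i\theta}z_1\,dz_2\wedge\dots\wedge dz_m\big)\wedge g(\theta)\,d\theta.
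\]

Let $\eta(x_n,t)\geq0$ be smooth and supported in $\{|x_n|<2,\ |t+1|<1/2\}$. Set
\[
Z(x_n):=\int\eta^2\Big(\frac{x_n+\tau t}{\sqrt\tau},t\Big)\,dt.
\]
The total $t$-derivative of the integrand has integral zero, so
\[
\frac{dZ}{dx_n}=-\frac1\tau\int(\p_t\eta^2)
\Big(\frac{x_n+\tau t}{\sqrt\tau},t\Big)\,dt,
\]
where $\p_t$ is the derivative in the second argument. Stokes' theorem on
$L\cap\{|z'|<\sqrt\tau\}$ yields
\[
\int Zg|H|^2\leq C\sqrt\tau\int\Big|\frac{dZ}{dx_n}\Big|\,g\,|H|.
\]
Rescaling multiplies $|H|$ by $\sqrt\tau$. On the rescaled flow the last
inequality therefore becomes
\[
\iint\eta^2g|H|^2\leq C\iint\eta\,|\p_t\eta|\,g\,|H|.
\]
By the Cauchy--Schwarz inequality,
$\iint\eta^2g|H|^2\leq C\iint|\p_t\eta|^2g$. Suitable cutoffs $\eta$ and $g$ now
give \eqref{eqn.cacc}.

\medskip
\emph{Step 3.}\quad
We run a De Giorgi iteration. Let $d:=r'-r$ and $r'':=(r+r')/2$. Take a cutoff
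$v=\eta(x_n,t)g(\theta)$, with $0\leq\eta,g\leq1$, which equals $1$ on $K_r$ and
is supported in $K_{r''}$. We may arrange that the derivatives of $\eta$ and $g$
of order $l\leq2$ are bounded by $Cd^{-l}$. By \eqref{eqn.ddt} and
\eqref{eqn.cacc},
\[
\sup_tE(r,t)\leq Cd^{-2}\iint_{K_{r''}}(1+|H|^2)\leq Cd^{-4}E(r').
\]
By the Michael--Simon inequality \cite{MS73} and \eqref{eqn.cacc},
\[
\int E(r,t)^{\frac{n-1}n}\,dt\leq C\iint\big(|\nabla v|+|H|v\big)
\leq Cd^{-3}E(r').
\]
Together these estimates give
\[
E(r)\leq C(r'-r)^{-5}E(r')^{1+1/n}.
\]
Apply this with $r'=2^{-l}$ and $r=2^{-l-1}$ for $l=0,1,2,\dots$. When $k$ is
large, $E(1)$ is small enough to force $E(2^{-l})\to0$. Thus $E(0)=0$, and the
open set $K_0$ is empty.

Consequently, in a fixed neighborhood of $X$, the flow is the disjoint union of
the two properly immersed flows $\{\theta>-\delta/2\}$ and
$\{\theta<-\delta/2\}$. By admissibility they converge as measures to $P_1$ and
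$P_2$, respectively, each with multiplicity one. By Lemma~\ref{lem.white} the
convergence is smooth, and their angles tend to $\theta_1$ and $\theta_2$. The
lemma follows.
\end{proof}

Next we turn the convergence along one sequence into exponential decay.

\begin{lemma}\label{lem.asym}
For large $\sigma_0$, the set $\{\sigma>\sigma_0\}\subset L$ has exactly two
components $L_1$ and $L_2$. There are vectors $c_\alpha\in P_\alpha^\perp$ such
that
\begin{equation}\label{eqn.decay}
w_\alpha+|\theta-\theta_\alpha|^2+|p_\alpha-c_\alpha|^2\leq Ce^{-6\sigma/5}
\quad\text{on }L_\alpha.
\end{equation}
\end{lemma}

\begin{proof}
The open sets
\[
U_\alpha:=\big\{w_\alpha<1/6,\ |\theta-\theta_\alpha|<\min(\delta,\pi)/4\big\}
\subset L
\]
have disjoint closures. By \eqref{eqn.thetaw},
$|\theta-\theta_\alpha|\leq C\sqrt{w_\alpha}$ on $U_\alpha$. We call the points
of the closed set $L\setminus(U_1\cup U_2)$ \emph{bad}.

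\medskip
\emph{Step 1.}\quad
Write $w=w_\alpha$ and $p=p_\alpha$. The components of $p$ satisfy $\cL p=0$.
The Gauss equation and $H=e^\perp$ give
$\mathrm{Ric}-\nabla^2x_n\geq-|A|^2$. Since $\nabla^2p=p(A)$, we have
$(1-w)|A|^2\leq|\nabla^2p|^2\leq|A|^2$. Bochner's formula thus gives
\[
\cL w\geq2(1-2w)|A|^2,\qquad|\nabla w|^2\leq4w|A|^2.
\]
It follows that $\cL(w^{2/3})\geq0$ wherever $0<w\leq1/6$.

On the other hand, $\sigma$ is convex and $D\sigma\cdot e=1$. Hence
$\cL\sigma\geq1$. Since $|\nabla\sigma|^2\leq5/4$, we get
$\cL(e^{-4\sigma/5})\leq0$.

Let $\tau_k$ be the sequence in \eqref{eqn.bd}. By Lemma~\ref{lem.sep} there are
numbers $\ve_k\to0$ such that $w_\alpha^{2/3}\leq\ve_k$ on
$\ol{U_\alpha}\cap\{q=\tau_k,\ \sigma\geq0\}$. Suppose that $\ell\geq0$ and that
$\{\sigma>\ell,\ q\leq\tau_k\}$ contains no bad point. The open set
$U_\alpha\cap\{\sigma>\ell,\ q<\tau_k\}$ is then relatively compact, and its
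boundary lies in $\{\sigma=\ell\}\cup\{q=\tau_k\}$. The maximum principle gives
\begin{equation}\label{eqn.mp}
w_\alpha^{2/3}\leq e^{-4(\sigma-\ell)/5}+\ve_k
\quad\text{on }U_\alpha\cap\{\sigma>\ell,\ q<\tau_k\}.
\end{equation}

\medskip
\emph{Step 2.}\quad
We show that $\sigma$ is bounded above on the set of bad points. Suppose not.
Let $z^k$ maximize $\sigma$ among the bad points with $q\leq\tau_k$. Put
$\ell_k:=\sigma(z^k)$ and $q_k:=q(z^k)$. Then $\ell_k\to\infty$ and
$q_k\to\infty$, and $\ell_k\leq2q_k$ for large $k$. By Lemma~\ref{lem.sep}, no
subsequence of $q_k$ is admissible. In particular $q_k/\tau_k\to0$.

By Lemma~\ref{lem.bd}-(ii), we can choose $t_k\in[-4,-3]$ such that $H$ and
$z^\perp$ tend to zero in $L^2_{loc}$ on $N_k:=M^{q_k}_{t_k}$. Points of $N_k$ in
a fixed ball come from points of $L$ with
\[
x_n\geq3q_k-O(\sqrt{q_k}),\qquad q=O(q_k).
\]
At such points $\sigma-\ell_k\to\infty$ and $q<\tau_k$. So they are not bad, and
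\eqref{eqn.mp} applies with $\ell=\ell_k$.

In every fixed ball, $N_k$ therefore splits for large $k$ into two open and
closed parts, corresponding to $U_1$ and $U_2$. On the $\alpha$-th part,
$w_\alpha\to0$ and $\theta\to\theta_\alpha$ uniformly. Pass to a subsequence
along which the area measures of the two parts converge. The $\alpha$-th limit
is supported in $P_\alpha$, since $z^\perp\to0$. It is invariant under
translations along $P_\alpha$, by the first variation formula and $H\to0$. Hence
it is a constant multiple of the area measure of $P_\alpha$.

By Lemma~\ref{lem.bd}-(i) both constants equal $1$. So this subsequence of $q_k$
is admissible, which is a contradiction.

We can now fix $\ell$ in \eqref{eqn.mp} and let $k\to\infty$. This gives
$\{\sigma>\ell\}\subset U_1\cup U_2$ and
\begin{equation}\label{eqn.wdecay}
w_\alpha+|\theta-\theta_\alpha|^2\leq Ce^{-6\sigma/5}
\quad\text{on }U_\alpha\cap\{\sigma>\ell\}.
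\end{equation}

\medskip
\emph{Step 3.}\quad
The orthogonal projection $U_\alpha\to P_\alpha$ is a local diffeomorphism whose
differential has singular values in $[\sqrt{5/6},1]$. Let $Y$ be the vector
field on $U_\alpha$ which projects to $e$. By \eqref{eqn.wdecay} we can choose
$\sigma_0>\ell$ so that $Y\cdot\nabla\sigma\geq1/2$ wherever $\sigma>\sigma_0$.

Let $N$ be a component of $\{\sigma>\sigma_0\}$, say $N\subset U_\alpha$. The
forward flow of $Y$ exists for all time and preserves $N$. By
\eqref{eqn.wdecay}, $p_\alpha$ has a limit $c(z)$ along the flow line of
$z\in N$, and
\[
|p_\alpha(z)-c(z)|\leq Ce^{-3\sigma(z)/5}.
\]
The flow covers translations of $P_\alpha$, so it carries a given path in $N$ to
paths of bounded length. Along these paths $\nabla p_\alpha$ tends to zero.
Hence $c$ is constant on $N$.

At time $\tau$, a fixed flow line in $N$ is at bounded distance from $\tau e$,
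and there $\sigma\geq\sigma_0+\tau/2$. Lifting radial segments from that point,
we see that $N$ contains a graph over a ball of radius $\tau/4$ in $P_\alpha$.
This graph stays at bounded distance from $P_\alpha$. Therefore
$\liminf_{\tau\to\infty}\int_NG_\tau\geq1$.

Since $\int_LG_\tau\leq2$, there are at most two components. By
\eqref{eqn.bd}, both values of $\alpha$ occur. The proof is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.main} for $\mu=1$}

The planes $P_1'$ and $P_2'$ are transverse in $\C^m$. After a translation in
$z'$, we may therefore assume that the $\C^m$-components of $c_1$ and $c_2$
vanish. This changes $\sigma$ only by a bounded amount.

Since $\psi_j'=\rho_j^{-2}\leq a_j$, we have
\[
0\leq\psi_j(y_n)\leq a_j|\theta-\theta_1|,\qquad
0\leq\phi_j-\psi_j(y_n)\leq a_j|\theta-\theta_2|.
\]
By \eqref{eqn.Phi} and \eqref{eqn.decay}, it follows that
$\Phi\leq C(1+|z'|^2)e^{-6x_n/5}$ when $x_n$ is large. Split $L$ into the parts
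$\{x_n\geq\tau/2\}$ and $\{x_n<\tau/2\}$. On the second part
$|z-\tau e|\geq\tau/2$ and $\Phi\leq m|z'|^2/2$. Using \eqref{eqn.hyp}, we obtain
\[
\int_L\Phi\,G_\tau\to0\quad(\tau\to\infty).
\]
By Lemma~\ref{lem.Phi} and Lemma~\ref{lem.mono}, this integral is nondecreasing
in $\tau$. Hence $\Phi\equiv0$.

Thus $L$ lies in the $(n+1)$-dimensional manifold parametrized by
\[
z_j=\xi_j\omega_j(h),\qquad z_n=\tfrac12s(h)^2-\tfrac12|\xi|^2+\Psi+ih,
\]
where $(\xi,h,\Psi)\in\R^m\times(0,\delta)\times\R$. The level sets of $\Psi$
are the translates $L_a+\Psi e$, so it remains to show that $d\Psi=0$ on $L$.

Let $\Omega:=e^{iy_n}dz_1\wedge\dots\wedge dz_n$, which is real on $L$. By
Lemma~\ref{lem.omega}, in these coordinates the K\"ahler form is
\[
\sum_{j=1}^m\xi_j\,d\xi_j\wedge dh+dx_n\wedge dh=d\Psi\wedge dh,
\]
and
\begin{align}
\Omega(\p_{\xi_1},\dots,\p_{\xi_m},\p_h)
&=-R\Big(1+\sum_j\frac{\xi_j^2}{\rho_j^2}\Big)\prod_j\rho_j\in\R,
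\label{eqn.O1}\\
\Omega(\p_{\xi_1},\dots,\p_{\xi_m},\p_\Psi)
&=e^{i\vartheta}\prod_j\rho_j\notin\R.\label{eqn.O2}
\end{align}
By \eqref{eqn.O2}, $dh$ does not vanish on any tangent space of $L$. Since $L$
is Lagrangian, $d\Psi=c\,dh$ on $L$ for some function $c$. The tangent space is
then spanned by $\p_{\xi_1},\dots,\p_{\xi_m}$ and $\p_h+c\,\p_\Psi$. Now
\eqref{eqn.O1} and \eqref{eqn.O2} force $c=0$.

So the connected manifold $L$ is properly immersed in a single translate of
$L_a\cong\R^n$. This immersion is a covering map, and hence a diffeomorphism.
\qed

\subsection{Proof of Theorem~\ref{thm.main} for $\mu\geq2$}

We have to show that no connected $L$ exists in this case.

\medskip
\emph{Step 1.}\quad
We claim that there are unit imaginary quaternions $u_1,\dots,u_n$ and a number
$\gamma\in[0,1)$ such that
\begin{equation}\label{eqn.poly}
(-1)^\mu e^{u_1\phi_1}\cdots e^{u_m\phi_m}e^{u_n\gamma\delta}=1.
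\end{equation}
If $\delta>\pi$, take $u_1=\dots=u_m=i$, and choose $u_n=\pm i$ and
$\gamma\delta\in[0,\pi]$ suitably.

Suppose that $\delta\leq\pi$. Then $\sum\phi_j\geq\pi$ by \eqref{eqn.mu}. Let
$l\geq2$ be the first index with $\phi_1+\dots+\phi_l\geq\pi$, and put
$\phi:=\phi_1+\dots+\phi_{l-1}\in(0,\pi)$. As $u$ and $v$ range over the unit
imaginary quaternions,
\[
\Re\big(e^{u\phi}e^{v\phi_l}\big)
=\cos\phi\cos\phi_l-\langle u,v\rangle\sin\phi\sin\phi_l
\]
fills a nondegenerate interval with left endpoint $\cos(\phi+\phi_l)$. Since
$\phi+\phi_l\in[\pi,2\pi)$, this interval contains $\cos(\phi+\phi_l+\ve)$ for
some $\ve\in(0,\delta)$. Unit quaternions with the same real part are conjugate,
so we can arrange that
\[
e^{u\phi}e^{v\phi_l}=e^{i(\phi+\phi_l+\ve)}.
\]
Take $u_j=u$ for $j<l$, $u_l=v$, $u_j=i$ for $j>l$, and $\gamma=1-\ve/\delta$.
Then \eqref{eqn.poly} holds.

\medskip
\emph{Step 2.}\quad
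Let $Q:=(dx_1+u_1dy_1)\wedge\dots\wedge(dx_m+u_mdy_m)$, and define
\[
\beta:=\Re\big(Q\,e^{u_n\gamma y_n}\big),\qquad
\Gamma:=(-1)^md\big(e^{x_n}\beta\big).
\]
Then
\[
\Gamma=e^{x_n}\Re\big[Q\wedge(dx_n+\gamma u_ndy_n)\,e^{u_n\gamma y_n}\big].
\]
By Lemma~\ref{lem.nance}, at each point $e^{-x_n}\Gamma$ is the pull-back of a
form of comass at most one under the linear map which multiplies $y_n$ by
$\gamma$. The Jacobian of this map on $TL$ is
$\sqrt{1-(1-\gamma^2)|\nabla y_n|^2}$.

Let $\beta_0$ and $\Gamma_0$ be the same forms for $u_1=\dots=u_n=i$ and
$\gamma=1$. These data also satisfy \eqref{eqn.poly}. Since $\theta=-y_n$, we
have $\Gamma_0|_L=e^{x_n}d\mathrm{vol}_L$. Therefore
\begin{equation}\label{eqn.gap}
(\Gamma_0-\Gamma)|_L\geq\frac{1-\gamma^2}2\,e^{x_n}|\nabla y_n|^2\,
d\mathrm{vol}_L.
\end{equation}

Regard $\beta$ as a constant $m$-form on $\C^m$ depending on the parameter
$y_n$. At $y_n=-\theta_\alpha$ it takes the value $1$ on the oriented plane
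$P_\alpha'$. For $\alpha=2$ this is \eqref{eqn.poly}. By Lemma~\ref{lem.nance},
this value is the maximum of $\beta$ over all planes and all $y_n$, so the first
derivatives vanish there.

It follows that, at $y_n=-\theta_\alpha$, the form $\beta$ is the volume form of
$P'_\alpha$ plus terms containing at least two components of $dp_\alpha$.
Moreover, every term of $\p\beta/\p y_n$ contains at least one such component.
The same is true of $\beta_0$. By \eqref{eqn.decay},
\begin{equation}\label{eqn.beta}
\big|(\beta_0-\beta)|_L\big|
\leq C\big(w_\alpha+|\theta-\theta_\alpha|^2\big)\leq Ce^{-6\sigma/5}
\quad\text{on }L_\alpha.
\end{equation}

\medskip
\emph{Step 3.}\quad
For large $T$, let $\eta=\eta(\sigma)\in[0,1]$ equal $1$ for $\sigma\leq T$ and
vanish for $\sigma\geq T+1$, with $|\nabla\eta|\leq C$. On
$L\cap\{\sigma\leq T+1\}$ the weight $e^{x_n}$ decays exponentially in $|z|$, so
Stokes' theorem applies there. We also have $e^{x_n}\leq e^{\sigma-|z'|/2}$.
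Hence \eqref{eqn.gap}, \eqref{eqn.beta} and \eqref{eqn.hyp} give
\begin{align*}
\frac{1-\gamma^2}2\int_L\eta\,e^{x_n}|\nabla y_n|^2
&\leq\Big|\int_Le^{x_n}d\eta\wedge(\beta_0-\beta)\Big|\\
&\leq Ce^{-T/5}\int_{L\cap\{T\leq\sigma\leq T+1\}}e^{-|z'|/2}
\leq Ce^{-T/5}.
\end{align*}
Letting $T\to\infty$, we find that $y_n=-\theta$ is constant. This contradicts
$\theta_1\neq\theta_2$, and the proof of Theorem~\ref{thm.main} is complete.
\qed

\subsection{Proofs of the corollaries}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor.anc}}]
The main theorem of \cite{LSS24} states that a flow satisfying these hypotheses
moves by translation. If the velocity is nonzero, we normalize it to $e$ by a
unitary map and a dilation, and apply Theorem~\ref{thm.main}. If it is zero, then
$\theta$ is locally constant but not constant. So $M_t$ is disconnected, and it
is a pair of planes by the argument at the beginning of
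Section~\ref{sec.proof}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor.C2}}]
(i) Finite entropy implies bounded area ratios. By the structure theorem for
blow-downs \cite{NT13,LLS21}, a blow-down of $L$ is a finite sum of Lagrangian
planes with integer multiplicities and constant angles, with convergence as in
\eqref{eqn.bd}. The total multiplicity is at most $2$, by the entropy bound.

If only one angle occurs, the proof of Lemma~\ref{lem.bd}-(i) shows that $\theta$
is constant. Then $e^\perp=H=0$, so $L$ is a minimal cylinder, that is, a union
of planes. Otherwise there are two planes of multiplicity one, whose angles
differ by a number in $(0,\pi)$. These planes are distinct and contain $e$, so
they meet along a line. Theorem~\ref{thm.main} now applies.

(ii) By \cite{LSS24}, such a flow is special Lagrangian, a union of planes, or a
translator. In the last case we apply (i).
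\end{proof}

\section{Appendix: proof of Lemma~\ref{lem.minor}}\label{sec.app}

Write $M=X+iY$ with $X$ and $Y$ real, and let $Y_l$ be the $l$-th row of $Y$.
For $0\leq r\leq1$ set
\[
M(r):=X+irY=\frac{1+r}2M+\frac{1-r}2\ol M.
\]
This is a convex combination of matrices of operator norm at most one, so
$\|M(r)\|\leq1$.

For $j\neq l$, let $D_{jl}(r)$ be the determinant obtained from $M(r)$ by
replacing the $l$-th row by $Y_l$ and deleting the $j$-th row. The matrix $M(0)$
is real and $Y_n=0$. Differentiating row by row, we get for $j\leq m$
\begin{equation}\label{eqn.A1}
\Im\det M^{(j)}=\int_0^1\sum_{l\leq m,\ l\neq j}\Re D_{jl}(r)\,dr.
\end{equation}

Fix $l$ and $r$, and let $N:=M(r)^{(l)}$. By Cramer's rule, the numbers
$D_{jl}(r)$ with $1\leq j\leq n$ and $j\neq l$ are, up to sign, the entries of
the row vector $Y_l\operatorname{adj}N$. The singular values of
$\operatorname{adj}N$ are products of $m-1$ singular values of $N$, and
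$\|N\|\leq1$. Therefore
\begin{equation}\label{eqn.A2}
\sum_{j\neq l}|D_{jl}(r)|^2\leq|Y_l|^2.
\end{equation}

Finally,
\[
2t_j\Re D_{jl}\leq b_lt_j^2+\frac{|D_{jl}|^2}{b_l}.
\]
Sum this over all $j,l\leq m$ with $j\neq l$, and integrate in $r$. By
\eqref{eqn.A1} and \eqref{eqn.A2},
\[
2\sum_{j=1}^mt_j\Im\det M^{(j)}
\leq\sum_{j=1}^mS_jt_j^2+\sum_{l=1}^m\frac{|Y_l|^2}{b_l},
\]
which is the desired inequality.\qed

\end{document}
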